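\documentclass[10pt,a4paper,reqno]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cl}{\mathsf{c}}
\newcommand{\demo}{\hfill$\blacktriangle$}

\begin{document}

\title{Coupled Ricci flow and the Dirac operator of a continuous metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
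\maketitle

\begin{abstract}
We show that the Dirac operator passes to uniform limits of Riemannian metrics whose scalar curvatures are bounded below. The limit metric need only be continuous. It carries a canonical self-adjoint Dirac operator with compact resolvent, for which the Lichnerowicz inequality and the index theorem hold, and the approximating operators converge to it in the norm resolvent sense. The scalar curvature bound cannot be omitted. We deduce this from a compactness theorem which has no curvature hypothesis: if metrics $g_i$ converge uniformly, and tensors or spinors $S_i$ are bounded in $L^p$, $p>1$, together with their $g_i$-covariant derivatives, then a subsequence converges strongly, and the weak limit of the derivatives is determined by the limit metric and the limit section. It also follows that a smooth local uniform limit of K\"ahler, $\mathrm G_2$ or $\mathrm{Spin}(7)$ metrics has the same reduction of holonomy. The proof couples the Ricci flow to a heat equation for the section, following Dwivedi's Ricci-harmonic flow.
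\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Scalar curvature is computed from two derivatives of a metric, yet a lower bound for it survives uniform convergence. This was discovered by Gromov \cite{Gro14}, and Bamler \cite{Bam16} gave a proof by Ricci flow. One may therefore say that a continuous metric has scalar curvature bounded below if it is a uniform limit of smooth metrics with a common lower bound. Burkhardt-Guim \cite{Bur19} characterized these metrics on closed manifolds by means of the Ricci flow. Carrying the tools of the smooth theory over to such limits is part of the programme in \cite{Gro14,Gro23}, and the oldest of these tools is the Dirac operator. The problem we address is whether a continuous metric with scalar curvature bounded below has a Dirac operator, and whether the Dirac spectra of the approximating metrics converge.

\medskip

The spectrum of the Hodge Laplacian is continuous in the $C^0$ topology \cite{Dod82}, because $d$ does not depend on the metric. The Dirac operator contains Christoffel symbols, and the results known to us all require control of a derivative. Its spectrum is continuous in the $C^1$ topology \cite{Lot02,Now13}. Bandara--McIntosh--Ros\'en \cite{BMR18} estimate the change of the operator by the $L^\infty$ norm of the perturbation, but assume a uniform bound on the first derivatives of the perturbation. Spinor methods have been extended to continuous $W^{1,n}$ metrics by Lee--LeFloch \cite{LL15}, and to $W^{1,p}$ metrics with $p>n$ by Cecchini--Hanke--Schick \cite{CHS22}. As far as we know, convergence of the spectrum under a scalar curvature bound alone was open even for a smooth limit. The same difficulty arises for holonomy. Its lower semicontinuity is known in the $C^1$ topology \cite{Mul}, where parallel transport converges. For convergence of connection Laplacians under Ricci curvature bounds, see \cite{Hon17}.

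\medskip

Our approach comes from the Ricci-harmonic flow of $\mathrm G_2$-structures introduced by Dwivedi \cite{Dwi26}. In that flow the metric moves, to leading order, by the Ricci flow, while the structure moves by a heat equation. When the evolution of the torsion $T$ is computed in \cite[\S4.2]{Dwi26}, the terms $\nabla\Ric$ contributed by the two parts cancel, and every remaining reaction term contains $T$ as a factor. We apply the same coupling to an arbitrary tensor or spinor. Since we impose no pointwise constraint on it, the heat equation can be taken to be linear.

\begin{definition}\label{def:flow}
Let $E$ be a tensor or spinor bundle associated with a fixed Euclidean bundle $V\cong TM$. The \emph{coupled flow} of a metric $g(t)$, an isometry $\iota(t):V\to(TM,g(t))$ and a section $S(t)$ of $E$ is the system
\begin{equation}\label{eq:CF}
\partial_tg=-2\Ric,\qquad \partial_t\iota=\Ric\circ\iota,\qquad \partial_tS=\Delta S. \tag{CF}
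\end{equation}
Here $E$ carries the connection induced by $g(t)$ through $\iota(t)$.
\end{definition}

The middle equation is Uhlenbeck's trick \cite{Ham86}. Along \eqref{eq:CF} the same cancellation gives $\heat\nabla S=\Rm*\nabla S$. If the initial metric is controlled only in $C^0$, then $|\Rm|$ may be of order $1/t$, and the maximum principle gives no uniform estimate. The main work, in \S\ref{sec:evol}, is an $L^p$ estimate which holds nevertheless. We write the curvature as a divergence plus a quadratic term, and absorb the errors into a weight built from the DeTurck gauge. Multiplying by a convex function of the metric is a device we take from the derivative estimates of Shi \cite{Shi89} and Simon \cite{Sim02}.

\medskip

In \S\ref{sec:compact} we prove the compactness theorem, Theorem~\ref{thm:main}. It says that Rellich's theorem, and the weak closedness of the graph of $\nabla$, both persist when the metric varies in the $C^0$ topology. The statement is local and involves no curvature. In \S\ref{sec:dirac} we use it to solve the problem above: Theorem~\ref{thm:dirac} constructs the Dirac operator of the limit metric and proves norm resolvent convergence. In \S\ref{sec:holonomy} we prove Theorem~\ref{thm:hol}, which shows that holonomy reductions and $L^p$ bounds on intrinsic torsion pass to smooth $C^0$ limits on any manifold. Some problems are collected in \S\ref{sec:questions}, and Appendix~\ref{sec:app} contains a stability estimate for the Ricci--DeTurck flow.

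\section{Preliminaries on natural bundles and the Ricci--DeTurck flow}\label{sec:prelim}

Manifolds have dimension $n\ge2$. Repeated indices are summed in an orthonormal frame $(e_a)$, and $\Delta=\nabla_a\nabla_a$. We write $\Rm_{ab}=[\nabla_a,\nabla_b]$ for the curvature acting on any bundle, and $R$ for the scalar curvature. The symbol $*$ denotes a bilinear operation defined by an equivariant map of representations. Such an operation is parallel.

Fix a smooth reference metric $g_\circ$, with Levi-Civita connection $\nabla^\circ$. Lebesgue, Sobolev and $C^j$ norms refer to $g_\circ$ unless we say otherwise. Let $V$ be $TM$ with the inner product $g_\circ$, and let $P$ be its orthonormal frame bundle or a spin structure. A \emph{natural bundle} is a bundle $E$ associated with $P$ by an orthogonal representation.

For a continuous metric $g$, let $b_g:V\to(TM,g)$ be the unique isometry which is symmetric and positive with respect to $g_\circ$. As in \cite{BG92}, we use it to identify the natural bundles of $g$ with those of $g_\circ$. It depends pointwise and smoothly on $g$. If $g$ is smooth, its Levi-Civita connection pulls back to a metric connection on $V$, hence on $E$. We define the section $\nabla^gS$ of the natural bundle $V^*\otimes E$ by $(\nabla^gS)(v)=\nabla_{b_gv}S$. Kato's inequality reads
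\begin{equation}\label{eq:kato}
\big|d|S|\big|_g\le|\nabla^gS|.
\end{equation}

Let $M$ be closed and let $\bar g$ be a smooth background metric. The Ricci--DeTurck flow is
\begin{equation}\label{eq:RD}
\partial_t\hat g=-2\Ric(\hat g)+\mathcal L_W\hat g,\qquad W^k=\hat g^{ij}\big(\hat\Gamma^k_{ij}-\bar\Gamma^k_{ij}\big).
\end{equation}
If $\partial_t\phi_t=-W\circ\phi_t$ and $\phi_0=\mathrm{id}$, then $g(t)=\phi_t^*\hat g(t)$ is a Ricci flow, and $\phi_t:(M,g(t))\to(M,\bar g)$ solves the harmonic map heat flow \cite[\S6]{Ham95}. We use the following result of Simon.

\begin{theorem}[\cite{Sim02}]\label{thm:simon}
There is $\eps(n)>0$ with the following property. For every $\bar g$ there are $\tau_{\bar g}>0$ and constants $C_m(\bar g)$ such that, if $g_0$ is smooth and $|g_0-\bar g|_{\bar g}\le\eps(n)$, then \eqref{eq:RD} has a smooth solution on $M\times[0,\tau_{\bar g}]$ starting at $g_0$, and $|\bar\nabla^m\hat g(t)|\le C_m(\bar g)\,t^{-m/2}$ for all $m\geq 0$.
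\end{theorem}

\section{The coupled flow of a metric and a section}\label{sec:flow}

In this section and the next, $M$ is closed, $1<p\le2$, and
\begin{equation}\label{eq:standing}
K^{-1}g_\circ\le\bar g\le Kg_\circ,\qquad |g_0-\bar g|_{\bar g}\le\eps\le\eps_0,\qquad 0<\tau\le\eps^2A^{-2}.
\end{equation}
Here $g_0$ is smooth, and $A=A(\bar g)\ge1$ is chosen so large that
\[
|\bar\nabla-\nabla^\circ|^2+|\nabla^\circ(\bar\nabla-\nabla^\circ)|+|\Rm(\bar g)|+\tau_{\bar g}^{-1}\le A^2 .
\]
The positive constants $c$, $C$ and $\eps_0<1$ depend only on $(M,g_\circ)$, $p$, $K$ and the natural bundles and operations involved. It is essential that they do not depend on $\eps$, on $A$, or on derivatives of $g_0$.

Let $S_0$ be a smooth section of $E$. By Theorem~\ref{thm:simon}, the Ricci flow from $g_0$ exists on $[0,\tau]$. The other two equations in \eqref{eq:CF} are linear. Hence \eqref{eq:CF} has a smooth solution on $[0,\tau]$ with initial data $(g_0,b_{g_0},S_0)$. We identify $V$ with $(TM,g(t))$ by $\iota(t)$. Then $\partial_t$ and $\nabla$ both preserve the fixed inner products on the natural bundles, and $\partial_td\mu=-R\,d\mu$ for $d\mu=d\mu_{g(t)}$.

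To compare sections at different times, we pass to the DeTurck gauge. Put
\[
L=d\phi_t\circ\iota(t):V\to\phi_t^*TM,\qquad U=b_{\hat g(t)}^{-1}L:V\to\phi_t^*V .
\]
Then $U$ is an isometry. It is the orthogonal factor in the polar decomposition of $L$ with respect to $g_\circ$. Since $U=I$ at $t=0$, it lifts continuously to $P$ and acts on all natural bundles. For a section $Z$ we write $\hat Z=(UZ)\circ\phi_t^{-1}$. As $\phi_t$ is an isometry from $g(t)$ to $\hat g(t)$, we have
\begin{equation}\label{eq:hat}
\nabla^{\hat g(t)}\hat S=\widehat{\nabla S}.
\end{equation}

\section{Evolution equations and integral estimates}\label{sec:evol}

\subsection{Evolution of the covariant derivative}

The next lemma is the linear form of the cancellation in \cite[\S4.2]{Dwi26}. It rests on the familiar fact that, under the Ricci flow, the Levi-Civita connection moves by the Yang--Mills flow.

\begin{lemma}\label{lem:T}
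Along \eqref{eq:CF}, the section $T=\nabla S$ satisfies $\heat T_a=2\,\Rm_{ab}T_b$.
\end{lemma}

\begin{proof}
Let $\dot\omega$ be the time derivative of the connection $\iota^{-1}\nabla\iota$ on $V$. The variation of the Christoffel symbols contributes $-\nabla_a\Ric_{jk}-\nabla_j\Ric_{ak}+\nabla_k\Ric_{aj}$ to $\langle\dot\omega_ae_j,e_k\rangle$, and the variation of $\iota$ contributes $\nabla_a\Ric_{jk}$. By the contracted Bianchi identity,
\[
\langle\dot\omega_ae_j,e_k\rangle=\nabla_k\Ric_{aj}-\nabla_j\Ric_{ak}=\langle(\nabla_b\Rm_{ba})e_j,e_k\rangle .
\]
Differentiating $T_a=\nabla_{\iota e_a}S$ gives
\[
\partial_tT_a=\nabla_a\Delta S+\Ric_{ab}T_b+(\nabla_b\Rm_{ba})S .
\]
Two applications of the Ricci identity give
\[
\Delta T_a=\nabla_a\Delta S+\Ric_{ab}T_b+(\nabla_b\Rm_{ba})S+2\,\Rm_{ba}T_b .
\]
We subtract the two equations.
\end{proof}

\subsection{Evolution of the gauge}

Give $\phi_t^*TM$ the metric $\bar g$, and the pullback of $\bar\nabla$ in both space and time. Set
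\[
H=L^*L-I=\phi_t^*\bar g-g(t),\qquad B=\nabla L,\qquad \beta=(|B|^2+A^2)^{1/2}\ge1 .
\]

\begin{lemma}\label{lem:gauge}
If $\eps_0$ is small enough, then on $[0,\tau]$
\begin{equation}\label{eq:H}
|H|\le C\eps,\qquad |\nabla H|\le C\beta,\qquad \heat|H|^2\le-c\beta^2+CA^2 .
\end{equation}
In particular $|\hat g(t)-\bar g|\le C\eps$. Moreover, for every smooth $4$-tensor $Q$,
\begin{equation}\label{eq:IBP}
\Big|\int_M\langle\Rm,Q\rangle\,d\mu\Big|\le C\int_M\big(\beta|\nabla Q|+\beta^2|Q|\big)\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $|H|\le\eps_1$ for a small constant $\eps_1$. The Bochner formula for the harmonic map heat flow expresses $\heat d\phi$ as $-d\phi\circ\Ric$ plus a term which is linear in $\Rm(\bar g)$ and cubic in $d\phi$. The first term is cancelled by $\partial_t\iota$, so
\begin{equation}\label{eq:L}
|\heat L|\le CA^2 .
\end{equation}
The tensor $\Gamma=L^{-1}B$ is the difference of the Levi-Civita connections of $g+H$ and $g$. Hence
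\[
2(g+H)_{kl}\Gamma^l_{ij}=\nabla_iH_{jk}+\nabla_jH_{ik}-\nabla_kH_{ij},
\]
and $c|B|\le|\nabla H|\le C|B|$. By \eqref{eq:L} we have $|\heat H|\le C\beta^2$. Therefore
\[
\heat|H|^2\le-2|\nabla H|^2+C|H|\beta^2\le-c\beta^2+CA^2
\]
once $\eps_1$ is small. The maximum principle and \eqref{eq:standing} give $|H|^2\le C\eps^2+CA^2t\le C\eps^2$. For small $\eps_0$ this is less than $\eps_1^2/4$, so by continuity the supposition holds on all of $[0,\tau]$.

Finally, the curvatures of the two connections are related by
\[
\Rm(g+H)_{ab}=\Rm_{ab}+\nabla_a\Gamma_b-\nabla_b\Gamma_a+[\Gamma_a,\Gamma_b].
\]
The left side is the pullback of $\Rm(\bar g)$, so it is bounded by $CA^2$. Integration by parts gives \eqref{eq:IBP}.
\end{proof}

We shall test the flow against fixed sections in the DeTurck gauge. For $0<\ell\le1$, we say that a smooth section $\eta$ of a natural bundle has \emph{scale} $\ell$ if $\|\eta\|_{C^j}\le\ell^{-j}$ for $j=0,1,2$.

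\begin{lemma}\label{lem:test}
If $\eta$ has scale $\ell$, then $\zeta=U^{-1}(\eta\circ\phi_t)$ satisfies
\[
|\zeta|\le1,\qquad|\nabla\zeta|\le C(\beta+\ell^{-1}),\qquad|\heat\zeta|\le C(\beta+\ell^{-1})^2 .
\]
Also $|\nabla^\circ\hat S|\circ\phi_t\le C(|\nabla S|+\beta|S|)$.
\end{lemma}

\begin{proof}
In this proof we use the pullback of $\nabla^\circ$ on the target. The choice of $A$, the bound $|\partial_t\phi|\le C|B|$ and \eqref{eq:L} show that, for this connection,
\[
|\nabla L|\le C\beta,\qquad|\heat L|\le C\beta^2 .
\]
The map $L$ stays in a compact set of invertible maps determined by $K$. The action of $U$ on a natural bundle is locally a smooth equivariant function of $L$. The chain rule therefore gives $|\nabla U^{\pm1}|\le C\beta$ and $|\heat U^{\pm1}|\le C\beta^2$.

The tension fields of $\phi$ with respect to $\bar g$ and $g_\circ$ differ by at most $CA$. Thus
\[
|\nabla(\eta\circ\phi)|\le C\ell^{-1},\qquad|\heat(\eta\circ\phi)|\le C(A\ell^{-1}+\ell^{-2}).
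\]
The product rule gives the estimates for $\zeta$. The last estimate follows by differentiating $\hat S\circ\phi=US$.
\end{proof}

\subsection{Integral estimates}

\begin{proposition}\label{prop:energy}
Let $Z$ be a smooth section of a natural bundle with $\heat Z=\Rm*Z$ on $[0,\tau]$. For $\delta>0$ put $f=(\delta^2+|Z|^2)^{1/2}$. If $\eps_0$ is small enough, then, with $C$ independent of $\delta$,
\begin{equation}\label{eq:energy}
\sup_{[0,\tau]}\int_Mf^p\,d\mu+\int_0^\tau\!\!\int_M\Big(f^{p-2}|\nabla Z|^2+\eps^{-2}\beta^2f^p\Big)d\mu\,dt\le C\int_Mf^p\,d\mu\,\Big|_{t=0}.
\end{equation}
\end{proposition}

\begin{proof}
Put $F=f^p$ and $Y=f^{p-2}|\nabla Z|^2$. Then
\[
|\nabla F|+|\nabla(f^{p-2}Z\otimes Z)|\le C\sqrt{FY}.
\]
Since $1<p\le2$ and $|\langle Z,\nabla Z\rangle|\le f|\nabla Z|$, we have
\[
\heat F\le pf^{p-2}\langle Z,\Rm*Z\rangle-(p-1)Y .
\]
Consider the weight $w=1+\theta\eps^{-2}|H|^2$, where $\theta\in(0,1)$ is small enough that $w\le2$. By \eqref{eq:H},
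\[
|\nabla w|\le C\theta\eps^{-1}\beta,\qquad\heat w\le\theta\eps^{-2}(-c\beta^2+CA^2).
\]
Integration by parts gives
\[
\frac d{dt}\int_MwF\,d\mu=\int_M\Big(w\heat F+F\heat w-2\langle\nabla w,\nabla F\rangle-RwF\Big)d\mu .
\]
The two curvature terms together have the form $\langle\Rm,Q\rangle$, with
\[
|Q|\le CF,\qquad|\nabla Q|\le C\sqrt{FY}+C\theta\eps^{-1}\beta F .
\]
Applying \eqref{eq:IBP}, we obtain
\begin{align*}
\frac d{dt}\int_MwF\,d\mu\le{}&\int_M\Big(-(p-1)Y-c\theta\eps^{-2}\beta^2F+C\eps^{-2}A^2F\Big)d\mu\\
&+C(1+\theta\eps^{-1})\int_M\big(\beta\sqrt{FY}+\beta^2F\big)d\mu .
\end{align*}
By Young's inequality, the second line is at most the integral of $\frac{p-1}2Y+C'(1+\theta^2\eps^{-2})\beta^2F$. None of $c,C,C'$ depends on $\theta$ or $\eps$. First fix $\theta$ with $C'\theta\le c/4$. Then take $\eps_0$ with $C'\le c\theta\eps_0^{-2}/4$. This leaves
\[
\frac d{dt}\int_MwF\,d\mu+\int_M\Big(\frac{p-1}2Y+\frac{c\theta}{2\eps^2}\beta^2F\Big)d\mu\le\frac{CA^2}{\eps^2}\int_MwF\,d\mu .
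\]
Since $A^2\eps^{-2}\tau\le1$, Gronwall's inequality proves \eqref{eq:energy}.
\end{proof}

We can now show that the flow changes $S$ and its covariant derivative very little. Write $d\bar\mu=d\mu_{\bar g}$.

\begin{proposition}\label{prop:smoothing}
Suppose $\|S_0\|_{L^p}+\|\nabla^{g_0}S_0\|_{L^p}\le1$. Put $Z_0=(S_0,\nabla^{g_0}S_0)$ and $\hat Z(t)=(\hat S(t),\nabla^{\hat g(t)}\hat S(t))$.
\begin{enumerate}
\item[(a)] For $t\in[0,\tau]$ we have $\|\hat Z(t)\|_{L^p}\le C$ and $\|\hat S(t)\|_{L^p}\le C\|S_0\|_{L^p}$.
\item[(b)] If $\eta$ has scale $\ell\ge\sqrt\tau$, then for $t\in[0,\tau]$
\[
\Big|\int_M\langle\hat Z(t)-Z_0,\eta\rangle\,d\bar\mu\Big|\le C\Big(\eps+\frac{\sqrt\tau}\ell\Big).
\]
\item[(c)] If $|S_0|\le1$, there is a section $\eta$ of $E$ with $\|\eta\|_{C^1}\le C\sqrt{\eps/\tau}$ and $\|S_0-\eta\|^2_{L^2}\le C\sqrt\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
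By Lemma~\ref{lem:T}, Proposition~\ref{prop:energy} applies to $Z=(S,\nabla S)$. It also applies to $S$ alone. Letting $\delta\to0$ and using \eqref{eq:hat} gives (a).

For the rest of the proof take $Z=(S,\nabla S)$ and $\delta=1$. Then $f^{2-p}\le f\le f^p$, and the right side of \eqref{eq:energy} is at most $C$. Put $\beta'=\beta+\ell^{-1}$. By \eqref{eq:energy} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:small}
\iint\beta'^2f^p\le C\Big(\eps^2+\frac\tau{\ell^2}\Big),\qquad
\iint\beta'|\nabla Z|\le\Big(\iint Y\Big)^{\frac12}\Big(\iint\beta'^2f^{2-p}\Big)^{\frac12}\le C\Big(\eps+\frac{\sqrt\tau}\ell\Big),
\end{equation}
where the integrals are over $M\times[0,\tau]$. With $\zeta$ as in Lemma~\ref{lem:test},
\[
\frac d{dt}\int_M\langle Z,\zeta\rangle\,d\mu=\int_M\Big(\langle\Rm*Z-RZ,\zeta\rangle+\langle Z,\heat\zeta\rangle-2\langle\nabla Z,\nabla\zeta\rangle\Big)d\mu .
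\]
By \eqref{eq:IBP} and Lemma~\ref{lem:test}, the absolute value of this is at most $C\int_M(\beta'|\nabla Z|+\beta'^2f)\,d\mu$. We integrate in time and use \eqref{eq:small}. Now
\[
\int_M\langle Z,\zeta\rangle\,d\mu=\int_M\langle\hat Z,\eta\rangle\,d\mu_{\hat g(t)},\qquad d\mu_{\hat g(t)}=(1+O(\eps))\,d\bar\mu .
\]
Together with (a), this proves (b).

For (c), let $\ell=\sqrt{\tau/\eps}$, so that $\sqrt\tau\le\ell\le1$. The maximum principle gives $|S|\le1$. Since $|\Delta S|\le C|\nabla Z|$, the estimate \eqref{eq:IBP} gives
\[
\Big|\frac d{dt}\int_M|S|^2d\mu\Big|=\Big|\int_M\big(2\langle S,\Delta S\rangle-R|S|^2\big)d\mu\Big|\le C\int_M\big(\beta|\nabla Z|+\beta^2f\big)d\mu .
\]
Hence, by \eqref{eq:small},
\begin{equation}\label{eq:norm}
\Big|\int_M\big(|\hat S(t)|^2-|S_0|^2\big)d\bar\mu\Big|\le C\sqrt\eps\qquad\text{for all }t\in[0,\tau].
\end{equation}
By \eqref{eq:energy} there is a time $t$ at which $\int\beta^2f^p\,d\mu\le C\eps^2/\tau$. At this time, Lemma~\ref{lem:test} and the Cauchy--Schwarz inequality give
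\[
\|\hat S\|_{W^{1,1}}\le C\int_M\beta f\,d\mu\le C\eps/\sqrt\tau .
\]
Let $\eta$ be the mollification of $\hat S(t)$ at length $\ell$, formed in a fixed finite set of trivializations. Then $\eta/C$ has scale $\ell$, and
\[
\|\hat S-\eta\|_{L^1}\le C\ell\,\|\hat S\|_{W^{1,1}}\le C\sqrt\eps .
\]
Expanding the squares and using (b) and \eqref{eq:norm}, we conclude that
\[
\int_M|S_0-\eta|^2d\bar\mu\le\int_M|\hat S-\eta|^2d\bar\mu+C\sqrt\eps\le C\sqrt\eps .\qedhere
\]
\end{proof}

\section{Compactness theorem}\label{sec:compact}

We now allow $M$ to be any manifold without boundary. No completeness is assumed.

\begin{definition}
Let $g$ be a continuous metric and let $1<p<\infty$. A \emph{$p$-bounded sequence over $g$} consists of smooth metrics $g_i\to g$, converging locally uniformly, and $W^{1,p}_\loc$ sections $S_i$ of a natural bundle $E$, such that $S_i$ and $\nabla^{g_i}S_i$ are bounded in $L^p_\loc$.
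\end{definition}

\begin{theorem}\label{thm:main}
Let $(g_i,S_i)$ be a $p$-bounded sequence over a continuous metric $g$.
\begin{enumerate}
\item[(i)] A subsequence of $S_i$ converges strongly in $L^p_\loc$.
\item[(ii)] If $S_i\to S$ in $L^p_\loc$, then $\nabla^{g_i}S_i$ converges weakly in $L^p_\loc$. The limit depends only on $g$ and $S$, and not on the sequence. We denote it by $\nabla^gS$.
\item[(iii)] If $g$ is smooth, then $S\in W^{1,p}_\loc$ and $\nabla^gS$ is its usual covariant derivative.
\end{enumerate}
\end{theorem}

\begin{proof}[Reductions and proof of (i)]
All three statements are local. Embed a coordinate ball in a torus, and extend $g_\circ$ from a smaller ball. Replace $g_i$ by $\chi g_i+(1-\chi)g_\circ$ and $S_i$ by $\chi'S_i$, where $\chi$ and $\chi'$ are cutoff functions in the smaller ball and $\chi=1$ near the support of $\chi'$. The new sequence is $p$-bounded. So we may assume that $M$ is closed. Since each $g_i$ is smooth, we may approximate and assume that each $S_i$ is smooth.

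By \eqref{eq:kato}, the functions $|S_i|$ are bounded in $W^{1,p}$. They are therefore bounded in $L^q$ for some $q>p$, and a subsequence converges almost everywhere to a finite function. Hence almost everywhere convergence of $S_i$ implies convergence in $L^p$. In particular, the case $p>2$ follows from the case $p=2$. We assume that $p\le2$, and scale so that $\|S_i\|_{L^p}+\|\nabla^{g_i}S_i\|_{L^p}\le1$.

The sections $S_i'=S_i/\sqrt{1+|S_i|^2}$ satisfy the same bound, and $|S_i'|\le1$. Given $\eps\le\eps_0$, choose a smooth $\bar g$ with $\sup|g-\bar g|_{\bar g}<\eps$, and put $\tau=\eps^2A(\bar g)^{-2}$. Then \eqref{eq:standing} holds with $g_0=g_i$ for all large $i$, and $K$ depends only on $g$. By Proposition~\ref{prop:smoothing}(c), all but finitely many $S_i'$ lie within $L^2$-distance $C\eps^{1/4}$ of a bounded subset of $C^1$. As $C$ is independent of $\eps$, the sequence $S_i'$ is totally bounded in $L^2$. A subsequence converges almost everywhere, and so does a further subsequence of $S_i=\sqrt{1+|S_i|^2}\,S_i'$. This proves (i).
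\end{proof}

The remaining statements depend on the next lemma. It replaces any sequence of metrics tending to $g$ by one common sequence.

\begin{lemma}\label{lem:common}
Let $M$ be closed, let $1<p\le2$, and let $g$ be continuous. There are smooth metrics $\gamma_k$, converging to $g$ uniformly, and smoothly if $g$ is smooth, with the following property. If $(g_i,S_i)$ is any $p$-bounded sequence over $g$ in $E$, with $S_i\to S$ and $\nabla^{g_i}S_i\wto T$ in $L^p$, then there are $\Sigma_k\in W^{1,p}$ such that
\[
\Sigma_k\to S,\qquad\nabla^{\gamma_k}\Sigma_k\wto T\qquad\text{in }L^p .
\]
If $S=0$, we may take $\Sigma_k=0$.
\end{lemma}

\begin{proof}
Choose smooth sections $\eta_1,\eta_2,\dots$ of $E\oplus(V^*\otimes E)$ with $|\eta_j|\le1$, whose span is dense in $L^{p/(p-1)}$. Choose $\ell_k$ so that $\eta_1,\dots,\eta_k$ have scale $\ell_k$. Let $\eps_k\downarrow0$ with $\eps_1\le\eps_0$, and choose smooth metrics $\bar g_k$ with $\sup|g-\bar g_k|_{\bar g_k}<\eps_k$. If $g$ is smooth, take $\bar g_k=g$. Put
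\[
\tau_k=\eps_k^2\min\{A(\bar g_k)^{-2},\ell_k^2\}.
\]

Fix $k$. For large $i$, let $\hat g_i^k$ be the time $\tau_k$ slice of the solution of \eqref{eq:RD} with background $\bar g_k$ and initial metric $g_i$. These metrics are bounded in every $C^m$ by Theorem~\ref{thm:simon}. They form a Cauchy sequence in $L^2$ by Lemmas~\ref{lem:gauge} and~\ref{lem:stab}. They therefore converge smoothly to a metric $\gamma_k$, and $|\gamma_k-\bar g_k|\le C\eps_k$. Interlacing two sequences shows that $\gamma_k$ does not depend on the sequence $g_i\to g$. If $g$ is smooth, the constant sequence shows that $\gamma_k$ is the time $\tau_k$ slice of a single smooth flow starting at $g$. In that case $\gamma_k\to g$ smoothly.

As before, we may assume that the $S_i$ are smooth and normalized. Let $\hat S_i^k$ be the section $\hat S(\tau_k)$ obtained from $(g_i,S_i)$. For fixed $k$, Proposition~\ref{prop:smoothing}(a) and the smooth convergence of $\hat g_i^k$ show that these sections are bounded in $W^{1,p}$. Let $\Sigma_k$ be a weak subsequential limit as $i\to\infty$. Parts (a) and (b) of that proposition give
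\[
\|(\Sigma_k,\nabla^{\gamma_k}\Sigma_k)\|_{L^p}\le C,\qquad\|\Sigma_k\|_{L^p}\le C\|S\|_{L^p},
\]
and, for $j\le k$,
\[
\Big|\int_M\big\langle(\Sigma_k,\nabla^{\gamma_k}\Sigma_k)-(S,T),\eta_j\big\rangle\,d\mu_{\bar g_k}\Big|\le C\eps_k .
\]
Since $d\mu_{\bar g_k}\to d\mu_g$ uniformly, $(\Sigma_k,\nabla^{\gamma_k}\Sigma_k)\wto(S,T)$. Theorem~\ref{thm:main}(i), applied to $(\gamma_k,\Sigma_k)$, shows that $\Sigma_k\to S$ strongly. If $S=0$, the second bound gives $\Sigma_k=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
We keep the reductions made above. Suppose that two $p$-bounded sequences over $g$ have the same limit $S$, and that their covariant derivatives have weak subsequential limits $T$ and $T'$. Let $\Sigma_k$ and $\Sigma_k'$ be given by Lemma~\ref{lem:common}. Then $(\gamma_k,\Sigma_k-\Sigma_k')$ is a $p$-bounded sequence over $g$, with limits $0$ and $T-T'$. Applying the last sentence of the lemma to this sequence gives $T-T'=0$. This proves (ii).

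If $g$ is smooth, then $\gamma_k\to g$ smoothly. Hence $\Sigma_k$ is bounded in $W^{1,p}$, and $\nabla^{\gamma_k}\Sigma_k$ converges weakly to the usual covariant derivative of $S$. This proves (iii).
\end{proof}

\begin{remark}
The convergence in (i) need not be uniform, even for parallel tensors. Let $(g,J)$ be the standard K\"ahler structure on $\mathbb R^4$, and let $X$ be a skew matrix with $e^XJ\ne Je^X$. Choose smooth functions $\vartheta_i(r)$ equal to $1$ near $r=0$ and to $0$ for $r\ge1/i$, with $|r\vartheta_i'|\le1/i$. Put $\Phi_i(x)=e^{\vartheta_i(|x|)X}x$. Then $\Phi_i^*g\to g$ uniformly, and $\Phi_i^*J$ is parallel for $\Phi_i^*g$. These tensors converge to $J$ away from the origin, but at the origin they all equal $e^{-X}Je^X$. In particular, parallel transport does not converge. \demo
\end{remark}

\section{The Dirac operator of a continuous metric}\label{sec:dirac}

Let $M$ be a closed manifold with a fixed spin structure. Let $\mathbb S$ be the complex spinor bundle, and let $\cl:V^*\otimes\mathbb S\to\mathbb S$ be Clifford multiplication. The Dirac operator of a smooth metric $g_i$ is $D_{g_i}=\cl\circ\nabla^{g_i}$. Given a continuous metric $g$, put
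\[
\mathcal H=L^2(\mathbb S,d\mu_g),\qquad\rho_i=(d\mu_{g_i}/d\mu_g)^{1/2},\qquad\mathcal D_i=\rho_iD_{g_i}\rho_i^{-1}.
\]
Thus $\mathcal D_i$ is a self-adjoint operator on $\mathcal H$ which is unitarily equivalent to $D_{g_i}$. In this section $(\cdot,\cdot)$ and $\|\cdot\|$ denote the $L^2$ inner product and norm for $d\mu_g$.

\begin{theorem}\label{thm:dirac}
Let $g$ be a continuous metric on $M$ which is the uniform limit of smooth metrics $g_i$ with $R(g_i)\ge\kappa_i$, where $\kappa_i\to\kappa\in\mathbb R$. There is a self-adjoint operator $D_g$ on $\mathcal H$ with compact resolvent, independent of the sequence $g_i$, such that the following hold.
\begin{enumerate}
\item[(i)] $(\mathcal D_i\mp\ii)^{-1}\to(D_g\mp\ii)^{-1}$ in operator norm. In particular, the eigenvalues of $D_{g_i}$ converge to those of $D_g$, with multiplicities.
\item[(ii)] Every $\psi$ in the domain of $D_g$ has a covariant derivative $\nabla^g\psi\in L^2$ in the sense of Theorem~\ref{thm:main}. Moreover $D_g\psi=\cl(\nabla^g\psi)$ and
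\[
\|\nabla^g\psi\|^2+\frac\kappa4\|\psi\|^2\le\|D_g\psi\|^2 .
\]
\item[(iii)] If $n$ is even, then $D_g$ reverses chirality and $\operatorname{ind}D_g^+=\hat A(M)$.
\item[(iv)] If $g$ is smooth, then $D_g$ is the usual Dirac operator.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $z=\pm\ii$ and $G_i(z)=(\mathcal D_i-z)^{-1}$. Suppose that $u_i\wto u$ in $\mathcal H$, and put $\psi_i=\rho_i^{-1}G_i(z)u_i$. Then $\psi_i$ and $D_{g_i}\psi_i=z\psi_i+\rho_i^{-1}u_i$ are bounded in $L^2$. The Lichnerowicz formula gives
\begin{equation}\label{eq:lich}
\int_M\Big(|\nabla^{g_i}\psi_i|^2+\frac{\kappa_i}4|\psi_i|^2\Big)d\mu_{g_i}\le\int_M|D_{g_i}\psi_i|^2d\mu_{g_i}.
\end{equation}
So $(g_i,\psi_i)$ is a $2$-bounded sequence over $g$. By Theorem~\ref{thm:main}, a subsequence converges in $L^2$ to some $\psi$, and
\begin{equation}\label{eq:limit}
\cl(\nabla^g\psi)=z\psi+u .
\end{equation}

We claim that $\psi$ depends only on $g$, $z$ and $u$. Take any sequence $g_i'\to g$ with scalar curvatures bounded below, and any $u'\in\mathcal H$. Let $\psi'$ be a subsequential limit constructed in the same way from $g_i'$, $\bar z$ and $u'$. Lemma~\ref{lem:common} gives approximations $\Sigma_k$ of $\psi$ and $\Sigma_k'$ of $\psi'$ for the \emph{same} metrics $\gamma_k$. The symmetry of $D_{\gamma_k}$ gives
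\[
\int_M\langle\cl(\nabla^{\gamma_k}\Sigma_k),\Sigma_k'\rangle\,d\mu_{\gamma_k}=\int_M\langle\Sigma_k,\cl(\nabla^{\gamma_k}\Sigma_k')\rangle\,d\mu_{\gamma_k}.
\]
On each side one factor converges weakly and the other strongly. Passing to the limit and using \eqref{eq:limit}, we obtain $(z\psi+u,\psi')=(\psi,\bar z\psi'+u')$, that is,
\[
(\psi,u')=(u,\psi').
\]
The right side does not involve $g_i$, $u_i$ or the subsequence, and $u'$ is arbitrary. This proves the claim. Writing $\psi=G(z)u$, we have shown that
\begin{equation}\label{eq:cc}
u_i\wto u\quad\Longrightarrow\quad G_i(z)u_i\to G(z)u\ \text{ strongly}.
\end{equation}

The operator $G(z)$ is linear and bounded. It is also compact. Indeed, if $u_j\wto u$, choose an increasing sequence $i_j$ with $\|G_{i_j}(z)u_j-G(z)u_j\|\le1/j$. Then \eqref{eq:cc}, applied to the metrics $g_{i_j}$, gives $G(z)u_j\to G(z)u$. It follows that $G_i(z)\to G(z)$ in norm. Otherwise there would be unit vectors $u_i$, converging weakly along a subsequence, with $G_i(z)u_i-G(z)u_i$ bounded away from zero, contrary to \eqref{eq:cc} and compactness.

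Next, $G(z)$ is injective. If $\psi=0$, then $\nabla^g\psi=0$ by Theorem~\ref{thm:main}(ii), and \eqref{eq:limit} gives $u=0$. The resolvent identities pass to the limit, so
\[
G(\ii)^*=G(-\ii),\qquad G(\ii)-G(-\ii)=2\ii\,G(\ii)G(-\ii)=2\ii\,G(-\ii)G(\ii).
\]
Thus $G(\ii)$ is compact, normal and injective, and each eigenvalue $\nu$ satisfies $\nu-\bar\nu=2\ii|\nu|^2$. Equivalently, $\nu^{-1}+\ii$ is real. Hence $D_g=G(\ii)^{-1}+\ii$ is self-adjoint with compact resolvent. This proves (i).

For (ii), write $\psi=G(\ii)u$ and take $u_i=u$. Then \eqref{eq:limit} says that $\cl(\nabla^g\psi)=D_g\psi$. Also $D_{g_i}\psi_i\to D_g\psi$ strongly, so the inequality follows from \eqref{eq:lich} and weak lower semicontinuity.

For (iii), the chirality operator anticommutes with each $\mathcal D_i$, hence with $D_g$. For small $r>0$, the spectral projections of $\mathcal D_i$ for $(-r,r)$ converge in norm to the projection onto $\ker D_g$. Their supertraces all equal $\hat A(M)$ by the Atiyah--Singer theorem, so the same holds in the limit. Finally, (iv) follows by taking the constant sequence $g_i=g$.
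\end{proof}

\begin{remark}
A change of the reference metric $g_\circ$ conjugates the operators $\mathcal D_i$ by uniformly convergent bundle isometries. By (i), it replaces $D_g$ by a unitarily equivalent operator. \demo
\end{remark}

\begin{remark}
The lower bound on scalar curvature cannot be dropped, even for a flat limit. The following example is of the type studied in \cite{DLV13}. On $(\mathbb R/2\pi\mathbb Z)^3$ with the trivial spin structure, and for even $k$, let $g_k$ be the metric with orthonormal coframe
\[
e^1=e^{\delta}(\cos kz\,dx+\sin kz\,dy),\qquad e^2=e^{-\delta}(-\sin kz\,dx+\cos kz\,dy),\qquad e^3=dz .
\]
Then $de^1=-ke^{2\delta}e^2\wedge e^3$ and $de^2=-ke^{-2\delta}e^3\wedge e^1$. Since $k$ is even, the dual frame lifts to the spin structure. In this frame,
\[
D_{g_k}=\sum_ae_a\cdot\partial_{e_a}\pm\frac k2\cosh2\delta ,
\]
where the sign depends on the choice of Clifford module. On spinors depending only on $z$, the eigenvalues form the set $\mathbb Z\pm k\sinh^2\delta$. Choose $\delta$ so that $k\sinh^2\delta=\frac12$. Then $g_k$ converges uniformly to the standard flat metric, which has no eigenvalue in $(0,1)$, while $\frac12$ is an eigenvalue of every $D_{g_k}$. Here $R(g_k)=-2k^2\sinh^22\delta\to-\infty$. \demo
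\end{remark}

\section{Holonomy and torsion under uniform convergence}\label{sec:holonomy}

We return to the geometric structures from which the coupled flow was taken.

\begin{theorem}\label{thm:hol}
Let $M$ be connected, let $G\subset\mathrm O(n)$ be a closed subgroup, and let $1<p<\infty$. Suppose that smooth metrics $g_i$ converge locally uniformly to a smooth metric $g$, and that each $g_i$ has a compatible $G$-structure with intrinsic torsion $\mathsf T_i$.
\begin{enumerate}
\item[(i)] If $\mathsf T_i$ is bounded in $L^p_\loc$, then a subsequence of the $G$-structures converges in $L^p_\loc$ to a $G$-structure of class $W^{1,p}_\loc$ compatible with $g$. Along this subsequence, $\mathsf T_i$ converges weakly to the intrinsic torsion of the limit.
\item[(ii)] If $\mathsf T_i\to0$ in $L^p_\loc$, then the holonomy group of $g$ is conjugate to a subgroup of $G$. In particular, this holds if the holonomy group of each $g_i$ is conjugate to a subgroup of $G$.
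\end{enumerate}
\end{theorem}

\begin{proof}
By \cite{Mos57}, $G$ is the stabilizer of a vector in some orthogonal representation of $\mathrm O(n)$. Let $E$ be the corresponding natural bundle. A $G$-structure is a section $S$ of $E$ with values in the orbit of that vector. Let $\mathfrak g_S\subset\mathfrak{so}(V)$ be the stabilizer of $S$. The intrinsic torsion is the unique $\mathsf T\in V^*\otimes\mathfrak g_S^\perp$ with $\nabla S=\mathsf T\cdot S$. Thus $\mathsf T=\Pi(S)\nabla S$ for a linear map $\Pi(S)$ which depends continuously on $S$, and $|\mathsf T|$ is comparable to $|\nabla S|$.

Under the hypothesis of (i), the sequence $(g_i,S_i)$ is $p$-bounded. By Theorem~\ref{thm:main}, a subsequence converges in $L^p_\loc$ and almost everywhere to some $S\in W^{1,p}_\loc$, and $\nabla^{g_i}S_i\wto\nabla^gS$. The orbit is compact, so $S$ takes values in it, and $\Pi(S_i)\to\Pi(S)$ boundedly almost everywhere. This proves (i). In case (ii) we have $\nabla^gS=0$, so $S$ is a smooth parallel $G$-structure.
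\end{proof}

\begin{remark}
For $G=\mathrm U(n/2)$, part (ii) says that a smooth $C^0$ limit of K\"ahler metrics is K\"ahler, with no assumption on the complex structures. When $M$ is closed and all $\mathsf T_i$ vanish, (ii) can also be obtained from Theorem~\ref{thm:simon} and the invariance of holonomy under the Ricci flow (see \cite{Ham95,Kot14}). That argument does not apply to incomplete manifolds or to nonzero torsion, and it does not give convergence of the structures. \demo
\end{remark}

\section{Further questions}\label{sec:questions}

\begin{question}
The constant in Proposition~\ref{prop:energy} degenerates as $p\downarrow1$. Does Theorem~\ref{thm:main}(i) hold for $p=1$?
\end{question}

\begin{question}
Does Theorem~\ref{thm:dirac} remain true if the metrics $g_i$ are uniformly bi-Lipschitz to $g$ and converge only in measure?
\end{question}

\begin{question}
Does the operator $D_g$ of a continuous metric satisfy Weyl's law?
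\end{question}

\appendix
\section{An $L^2$ stability estimate for the Ricci--DeTurck flow}\label{sec:app}

Continuous dependence on $C^0$ initial data is due to Koch--Lamm \cite{KL12}; see also \cite{Bur19}. We give a short proof of the version we need, for a fixed background on a closed manifold. In this appendix, norms, derivatives and integrals refer to $\bar g$.

\begin{lemma}\label{lem:stab}
There are $\eps_2(n)>0$ and $C(n)$ with the following property. If $\hat g$ and $\hat g'$ are smooth solutions of \eqref{eq:RD} on $[0,\tau]$, with $\tau\le A^{-2}$ and $|\hat g-\bar g|,\,|\hat g'-\bar g|\le\eps_2$, then
\[
\|\hat g(\tau)-\hat g'(\tau)\|_{L^2}\le C\|\hat g(0)-\hat g'(0)\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Put $h=\hat g-\bar g$, $h'=\hat g'-\bar g$, $v=h-h'$ and $N=|\nabla h|^2+|\nabla h'|^2$. By \cite[Lemma~2.1]{Shi89}, equation \eqref{eq:RD} has the form
\[
\partial_th=\nabla_a(\hat g^{ab}\nabla_bh)+q(h)(\nabla h,\nabla h)+r(h)\big(\Rm(\bar g)\big),
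\]
where the coefficients of the bilinear map $q$ and the linear map $r$ are universal smooth functions of $h$. Subtracting the two equations gives
\[
\partial_tv=\nabla_a\big(\hat g^{ab}\nabla_bv+O(\sqrt N|v|)\big)+O\big(\sqrt N|\nabla v|+(N+A^2)|v|\big).
\]
Let $w=1+m(|h|^2+|h'|^2)$, where $m\eps_2\le1$ and $\eps_2\le\frac12$. Then $1\le w\le3$ and $|\nabla w|\le4\sqrt N$. Write
\[
X=\sqrt N|v||\nabla v|+(N+A^2)|v|^2 .
\]
Integrating by parts in the equation for $v$, and in the equations for $h$ and $h'$, we get
\[
\int_Mw\,\partial_t|v|^2\le\int_M\big(-|\nabla v|^2+CX\big),\qquad\int_M|v|^2\,\partial_tw\le\int_M\big(-mN|v|^2+CX\big).
\]
Here $C$ depends only on $n$, because each error term containing $m$ also contains a factor $|h|$ or $|h'|$. Adding the two inequalities and using Young's inequality gives
\[
\frac d{dt}\int_Mw|v|^2\le(C^2+2C-m)\int_MN|v|^2+2CA^2\int_M|v|^2 .
\]
We take $m=C^2+2C$ and $\eps_2=\min\{1/m,1/2\}$, and apply Gronwall's inequality.
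\end{proof}

\end{document}
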